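\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{{\rm D}}
\newcommand{\Cr}{{\cal C}}
\newcommand{\G}{{\cal G}}
\newcommand{\Q}{{\cal Q}}
\newcommand{\mm}{{\bf m}}
\newcommand{\HH}{{\bf H}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof.}}{\hfill$\square$\end{trivlist}}
\numberwithin{equation}{section}
\title{Dimension of the equilibrium measure of a holomorphic correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
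\maketitle

\begin{abstract}
Let $F$ be a holomorphic correspondence on a compact Riemann surface, with more preimages than images. We prove that its equilibrium measure $\mu$ is exact dimensional and that, unless $F$ preserves an affine structure, $\dim\mu=\min(\kappa,h/\chi)$. Here $\chi$ is the Lyapunov exponent, $h$ is the entropy of the preimages of a generic point, and $\kappa$ is $1$ or $2$ according to whether or not $\mu$ charges an analytic arc. No hyperbolicity, separation or Diophantine condition is assumed. As an application, we bound from below the dimension of compact sets whose preimages are shared by two rational functions.
\end{abstract}

\noindent{\it Keywords:} Correspondence, Equilibrium measure, Hausdorff dimension, Inverse branch, Exact overlaps

\section{Introduction}

Let $f$ and $g$ be rational functions with $\deg f>\deg g$, and let $K$ be an infinite compact set with $f^{-1}(K)\subset g^{-1}(K)$. How large must $K$ be? Such a set is backward invariant under the multivalued map $F=f\circ g^{-1}$. For polynomials, Dinh \cite{Dinh} constructed an equilibrium measure $\mu$ for $F$, and showed that it describes the distribution of preimages and of repelling periodic points. Its potential is bounded, so $K$ has positive capacity. This led to the description of the infinite uniqueness sets for polynomials. Dinh and Sibony \cite{DS} extended the construction of $\mu$ to compact K\"ahler manifolds. The finer question of the dimension of $\mu$ is mentioned in \cite[\S3]{Dinh}. It is the subject of this article.

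For a rational map of degree $d$, one has $\dim\mu=\log d/\chi$, where $\chi$ is the Lyapunov exponent (Manning \cite{Manning}, Przytycki \cite{Prz}, Ma\~n\'e \cite{Mane}). Zdunik \cite{Zdunik} proved that this number is less than $2$ except for Latt\`es maps. The formula reflects the fact that distinct inverse branches have disjoint images. For a correspondence, a point may lie in the images of exponentially many inverse branches. Two branches may coincide, or be distinct and extremely close.

We show that only exact coincidences affect the dimension. For every correspondence on a compact Riemann surface which has more preimages than images and preserves no affine structure,
$$\dim\mu=\min\Big(\kappa,\frac h\chi\Big),\qquad h=\lim_{n\to\infty}\frac1n\,\big(\mbox{entropy of the $n$-th preimages of a generic point}\big).$$
Here $\kappa=1$ if $\mu$ charges a real-analytic arc, and $\kappa=2$ otherwise (Theorem \ref{main}). Critical points are allowed in the support of $\mu$. The formula also holds for contracting stationary measures of correspondences of arbitrary degrees (Theorem \ref{general}). For $F=f\circ g^{-1}$ with polynomials of coprime degrees, $h=\log\deg f$. In that case $\chi$ has recently been expressed through a Green function by Hemmingsson, Lyubich, Matus de la Parra and Mukherjee \cite{HLMM}.

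The formula is the analogue for correspondences of the exact overlaps conjecture. For conformal iterated function systems, Feng and Hu \cite{FH} and Mihailescu and Urba\'nski \cite{MU} proved exact dimensionality; see \cite{rep} for multivalued repellers. Their formula involves a conditional entropy of the unknown measure, and the difficulty is to compute that entropy. Hochman \cite{Hochman} did so for self-similar measures on the line, assuming that distinct compositions are exponentially separated. Under such a hypothesis, the result was extended to M\"obius maps by Hochman and Solomyak \cite{HS} and by Rapaport and Ren \cite{RR}, to analytic maps of an interval by Rapaport \cite{Rap}, and to finite systems of holomorphic contractions by Z.~Feng and Rapaport \cite{FR}. For self-similar measures on the line, the hypothesis was removed in 2026 by OpenAI \cite{OAI} and by Kittle and Kogler \cite{KK}. Their proofs use the small entropy of sums of independent copies of the translation part, and so depend on the maps being affine. Our argument uses the nonlinearity of the maps instead, and does not rely on these results.

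The article is organized as follows. In Section 2 we state the theorems. We then replace $F$ by a countable system of contractions of a disc, by inducing in the manner of Young \cite{Young}. In Section 3 we follow \cite{FH} to express the dimension as a mutual information, and we show that the measure lives on sets that are sparse at any prescribed scale. In Section 4 we prove that the derivative of a long random branch is almost uniformly distributed at an exponentially small scale. The comparison of two branches used there is inspired by Dolgopyat's non-integrability condition \cite{Dolgopyat}, and the use of the central limit theorem comes from \cite{Hochman}.

Section 5 contains the main step. Replacing a branch by a nearby one translates the measure by a small vector, multiplied by a random derivative. By an averaging argument of Marstrand type, this moves the measure off its sparse set, however small the vector is. So a typical point reveals which branch produced it. But the dimension fixes the amount of information that a point can reveal, and the formula follows. Section 6 gives applications and examples.

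Affine correspondences must be excluded (Examples \ref{ex}). We do not decide whether $\mu$ is absolutely continuous when $h>2\chi$, and we do not treat manifolds of higher dimension.

Throughout, $\D(x,r)$ is a closed disc, $\delta_x$ is a Dirac mass, and $\log$ is in base $2$. Positive constants $c$, $C$ may change from line to line. We write $H$ for Shannon entropy and $I$ for mutual information. For a random point $Y\in\C$, $[Y]_T$ is the dyadic square of side $2^{-\lfloor T\rfloor}$ containing it, and $H_T(Y):=H([Y]_T)$. This number changes by $O(M+1)$ if $T$ changes by $M$, if $Y$ is moved by at most $2^{M-T}$, or if a $2^M$-bi-Lipschitz map is applied. If $Y$ has law $\theta$, then $H_T(Y)=-\EE\log\theta(\D(Y,2^{-T}))+O(1)$.

\section{Holomorphic correspondences}

Let $X$ be a compact connected Riemann surface with a smooth conformal metric. A {\it correspondence} $F=\pi_2\circ\pi_1^{-1}$ is given by a compact Riemann surface $\Gamma$, possibly disconnected, and holomorphic maps $\pi_1,\pi_2:\Gamma\to X$ which are constant on no component. Their degrees are $d_1$ and $d_2$. Let $\Cr$ be the image under $\pi_2$ of the critical points of $\pi_1$ and $\pi_2$, and put $\varrho(x):=\min(1,\dist(x,\Cr))$.

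A {\it path} from $x_0$ is a sequence $\omega=(e_n)_{n\ge0}$ in $\Gamma$ with $\pi_2(e_n)=x_n$, where $x_{n+1}:=\pi_1(e_n)$. Choosing each $e_n$ uniformly in its fibre, with multiplicity, defines a probability $\PP_x$ on the paths from $x$. The law of $x_n$ is $\mu_n^x:=d_2^{-n}(F^n)^*\delta_x$. Its entropy takes the same value $H_n$ for all $x$ outside a finite set. The sequence $H_n$ is subadditive, and we put
$$h:=\lim H_n/n\le\log d_2 .$$
Equality holds exactly when, for every $n$, a generic point has $d_2^n$ distinct $n$-th preimages.

If the path avoids $\Cr$, let $\gamma_n$ be the germ of $\pi_1\circ\pi_2^{-1}$ determined by $e_n$, and let $G_n:=\gamma_{n-1}\circ\cdots\circ\gamma_0$. Locally $\pi_1$ and $\pi_2$ are power maps. Hence $\gamma_n$ is defined and injective on $\D(x_n,c\varrho(x_n))$, and on this disc
\begin{equation}\label{dist}
\big|\log\|\gamma_n'\|\big|\le C-C\log\varrho(x_n),\qquad \big|\nabla\log\|\gamma_n'\|\big|\le C/\varrho(x_n).
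\end{equation}

Let $\mu$ be a probability measure with $F^*\mu=d_2\mu$. Then $\PP:=\int\PP_x\,d\mu(x)$ is invariant under the shift. We call $\mu$ {\it admissible} if it has no atoms, $\PP$ is ergodic, $\log\varrho\in L^1(\mu)$, and
$$\chi:=-\int\log\|\gamma_0'(x_0)\|\,d\PP>0 .$$
Put $\kappa:=1$ if $\mu$ charges a regular real-analytic arc, and $\kappa:=2$ otherwise. We say that $\mu$ is {\it exact dimensional} if $\log\mu(\D(x,r))/\log r$ tends $\mu$-almost everywhere to a constant $\dim\mu$ as $r\to0$.

When $d_1<d_2$, the normalized pull-backs of a smooth volume form converge to the {\it equilibrium measure} $\mu$. It satisfies $F^*\mu=d_2\mu$ and integrates all quasi-subharmonic functions \cite[Corollaire 5.3]{DS}. In particular it has no atoms and integrates $\log\varrho$.

An {\it affine structure} is an atlas whose transition maps have the form $az+b$. Locally, this is the same as a flat conformal metric up to a constant factor. We call $F$ {\it affine} if, outside a finite set, $X$ has an affine structure in which all local branches of $F$ are affine. Power maps, Chebyshev polynomials and Latt\`es maps are examples.

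\begin{theorem}\label{main}
Let $F$ be a correspondence with $d_1<d_2$. Its equilibrium measure $\mu$ is admissible and exact dimensional, and $\chi\ge\frac12\log(d_2/d_1)$. If $F$ is not affine, then
$$\dim\mu=\min(\kappa,h/\chi).$$
\end{theorem}

We will deduce this from a statement in which the degrees are arbitrary. To formulate it, we attach an affine structure to almost every path.

\begin{lemma}\label{pesin}
Let $\mu$ be admissible. For $\PP$-almost every path there is a disc around $x_0$ on which all the $G_n$ are defined and injective, avoid $\Cr$, and satisfy $\|G_n'\|\le2\|G_n'(x_0)\|=2^{-n\chi+o(n)}$. On this disc, the pull-backs of the metric by $G_n$, divided by $\|G'_n(x_0)\|$, converge to a flat metric.
\end{lemma}

\begin{proof}
By Birkhoff's theorem, $\|G_n'(x_0)\|=2^{-n\chi+o(n)}$ and $\varrho(x_n)=2^{o(n)}$. So $\sum\|G_n'(x_0)\|/\varrho(x_n)$ converges. Put $u_n:=\log\|G_n'\|-\log\|G_n'(x_0)\|$, and let $r$ be small. If $|u_n|\le1$ on $\D(x_0,r)$, the image of this disc lies in $\D(x_n,c\varrho(x_n))$. Then (\ref{dist}) gives $|u_{n+1}-u_n|\le Cr\|G_n'(x_0)\|/\varrho(x_n)$. By induction, $|u_n|\le1$ for all $n$, and $u_n$ converges uniformly. The curvature of the rescaled metrics tends to $0$.
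\end{proof}

Let $\sigma_\omega$ be the resulting germ of affine structure at $x_0$. It is the pull-back by $\gamma_0$ of the structure of the shifted path. So if $\sigma_\omega$ is $\PP_x$-almost surely constant, the same holds at the preimages of $x$. By ergodicity, this happens for almost every $x$ or for almost no $x$. In the second case we call $\mu$ {\it nonlinear}.

\begin{theorem}\label{general}
Let $\mu$ be an admissible measure of any correspondence. Then $\mu$ is exact dimensional and $\dim\mu\le\min(\kappa,h/\chi)$. Equality holds if $\mu$ is nonlinear.
\end{theorem}

Let $U\subset X$ be a simply connected domain. A {\it branch} on $U$ is a finite or infinite family of paths depending holomorphically on $x_0\in U$. It defines maps $G_n:U\to X$. It is {\it regular} if $G_n(U)\cap\Cr=\emptyset$ for every $n$ less than its length. A regular branch is determined by its path at one point. If it has length $n$ and $G_n(U)\cap\Cr=\emptyset$, it has exactly $d_2$ extensions of length $n+1$. Consequently, the measure $\mm$ induced by $\PP_x$ on the infinite regular branches does not depend on $x\in U$.

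Suppose that $d_1<d_2$. Let $S$ be the sum of the masses $d_2^{-n}\delta_{x_0}$ over all paths of length $n\ge0$ ending in $\Cr$. There are at most $d_1^n\#\Cr$ such paths, so $S$ is a finite atomic measure. The next lemma is the one-dimensional form of the construction in \cite[\S3]{Dinh}.

\begin{lemma}\label{branches}
The mass of $\mm$ is at least $1-S(U)$. For $\lambda>d_1/d_2$ and $\mm$-almost every branch, $\|G_n'\|^2=O(\lambda^n)$ on compact subsets of $U$.
\end{lemma}

\begin{proof}
A regular branch of length $n$ whose last image meets $\Cr$ contains a path from $U$ to $\Cr$. Distinct branches contain distinct paths, which gives the first claim. The areas of the images $G_n(U)$, counted with multiplicity, add up to at most $d_1^n\,{\rm area}(X)$. By Borel--Cantelli, they are almost surely $O(\lambda^n)$. For holomorphic discs of small area, the squared derivative on a compact subset is bounded by a constant times the area. This is the area--diameter lemma of \cite{BD}, combined with Cauchy's estimate.
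\end{proof}

\noindent{\bf Theorem \ref{general} implies Theorem \ref{main}.} Any two points $x,z$ lie in a simply connected domain $U$ with $S(U)$ arbitrarily close to $S(\{x,z\})$. Indeed, take a thin neighbourhood of an arc which avoids the other atoms. If $S(U)<1$, Lemma \ref{branches} couples the paths from $x$ and $z$ so that they are asymptotic with positive probability. For $\mu$-almost every $x$, the empirical measures of the paths from $x$ converge almost surely to the ergodic component of $x$. Hence there is only one component. Lemma \ref{branches} also gives the bound on $\chi$, so $\mu$ is admissible.

Suppose that $\mu$ is not nonlinear. Fix a $\mu$-typical point $x$ at which $\sigma_\omega$ is almost surely constant. Let $U\ni x$ be simply connected with $S(U)<1/2$. For almost every regular branch on $U$, the images of a compact set shrink exponentially, while $\varrho(x_n)=2^{o(n)}$. So the limit in Lemma \ref{pesin} exists on all of $U$. By analytic continuation, it is one affine structure $\sigma_U$ for almost all these branches.

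Let $U'$ be another such domain and $z\in U\cap U'$. The two families of branches give two sets of paths from $z$, each of probability greater than $1/2$. Hence $\sigma_U=\sigma_{U'}$ near $z$. We obtain an affine structure $\sigma$ outside the finite set where $S(\{z\})\ge1/2$. If $z$ is not an atom of $S$, we can make $S(U)$ arbitrarily small, so almost every path from $z$ has limit $\sigma$. The preimages of such a point are not atoms either. Thus $\gamma^*\sigma=\sigma$ for every branch $\gamma$ at $z$, and $F$ is affine.\hfill$\square$

\medskip
We now pass to independent contractions. Let $\Delta$, $\Delta_0$, $\Delta_1$ be the open discs of centre $0$ and radii $1$, $1/100$, $1/200$. Consider injective holomorphic maps $g_a:\Delta\to\Delta_0$, chosen with probabilities $p_a$. For a word $w=a_1\cdots a_n$ put
$$g_w:=g_{a_1}\circ\cdots\circ g_{a_n},\qquad p_w:=\prod p_{a_i},\qquad \ell(w):=-\log|g_w'(0)|.$$
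Random words always have independent letters. The {\it stationary measure} $\nu$ is the law of $Z:=\lim g_{a_1\cdots a_n}(0)$. The {\it exponent} of the system is $\lim\ell(w)/n$. Its {\it entropy} is $\lim H(g_w)/n$, where $H(g_w)$ is the entropy of the random map.

\begin{proposition}\label{induce}
Let $\mu$ be admissible. There are a coordinate disc $\Delta\subset X$ and a countable family of injective regular branches $g_a:\Delta\to\Delta_0$, of lengths $\tau(a)$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The numbers $p_a:=d_2^{-\tau(a)}$ have sum $1$, and $\bar\tau:=\sum p_a\tau(a)<\infty$.
\item[\rm(ii)] $c\,\mu|_{\Delta_1}\le\nu\le\bar\tau\mu$. The exponent is $\bar\tau\chi$ and the entropy is $\bar\tau h$.
\item[\rm(iii)] If $\kappa=1$, then $\nu(\R)=1$ and all the $g_a$ are real.
\item[\rm(iv)] If $\mu$ is nonlinear, there are two sequences of words, of lengths $1,2,\ldots$, along which $g_w''/g_w'$ converges to two different limits.
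\item[\rm(v)] Some meromorphic function $\zeta$ on $X$ is holomorphic and injective near $\overline\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it The disc.} Fix a nonconstant meromorphic function $\zeta$. Choose a $\mu$-typical point $x^*$ which is neither a pole nor a critical point of $\zeta$. We require that any germ $G_n$ fixing $x^*$ be the identity, which excludes a countable set. If $\kappa=1$, we take $x^*$ in the support of the restriction of $\mu$ to an analytic arc, and a coordinate in which this arc is real. Let $\Delta$ be a small disc centred at $x^*$, rescaled to radius $1$. Then (v) holds.

Let $\G$ be the set of infinite regular branches on $\Delta$ such that, for every $j\ge1$:
\begin{quote}
$G_j$ is injective, and if $G_j(\Delta)$ meets $\Delta_0$, then it lies in $\Delta$ and has diameter at most $1/1000$.
\end{quote}
Since $\|G_n'\|\to0$, almost every path from $x^*$ has a last visit to $x^*$. So the paths that never return have positive probability. Since the returns are identity germs, conditioning on these paths does not change the law of $\sigma_\omega$. By Lemma \ref{pesin}, almost every such path belongs to $\G$ once $\Delta$ is small enough. We can therefore fix $\Delta$ so that $\mm(\G)>0$ and, in the nonlinear case, $\sigma_\omega$ is not almost surely constant on $\G$.

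{\it Returns.} Call $n\ge1$ a {\it return} of $G\in\G$ if $G_n(\Delta)\subset\Delta_0$ and the part of $G$ after time $n$ extends to an element $G'$ of $\G$. Let $a$ be the part of $G$ before its first return, so that $G$ is $a$ followed by $G'$.

We claim that $a$ followed by any $G''\in\G$ is an element of $\G$ with the same first return. It lies in $\G$ because the defining conditions pass to subsets of $\Delta$. Suppose that it had an earlier return, which cuts $a$ into two pieces. The second piece then extends to $\Delta$ and satisfies the conditions up to its length. Its image meets $\Delta_0$, so it lies in $\Delta$. This piece followed by $G'$ is therefore in $\G$. So $G$ has the same earlier return, a contradiction.

Let $A$ be the set of paths which start in $\Delta_1$ and extend to an element of $\G$. Then $\PP(A)=\mu(\Delta_1)\mm(\G)>0$. Follow a branch of $\G$ from a $\mu$-typical point $x\in\Delta$. Almost surely, the shifted path lies in $A$ with frequency $\PP(A)$. By the diameter condition, each such time is a return, both for the branch and for its continuation after any earlier return. It is thus one of the successive first returns $n_1<n_2<\cdots$. By the claim, under $\mm(\,\cdot\,|\G)$ the pieces between these times are independent, with law $p_a=d_2^{-\tau(a)}$. Since $n_k=O(k)$, the law of large numbers gives (i) and $n_k\sim\bar\tau k$.

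The map $G_{n_k}$ has the law of $g_w$ for a random word of length $k$. This gives the value of the exponent. It also gives (iv), because $G_{n_k}''/G_{n_k}'$ is a normal family on $\Delta$ whose limit determines $\sigma_\omega$.

{\it Measure and entropy.} The law of $x_{n_k}$ tends to $\nu$. For continuous $\varphi\ge0$, Birkhoff's theorem shows that the limit values of $k^{-1}\sum_{j\le k}\varphi(x_{n_j})$ lie between $\bar\tau\int_A\varphi(x_0)\,d\PP$ and $\bar\tau\int\varphi\,d\mu$. Taking expectations gives the bounds on $\nu$.

By Kingman's theorem, $-n^{-1}\log\mu^x_n(\{x_n\})\to h$ almost surely. So $x_n$ lies with probability $1-o(1)$ in a set of $2^{n(h+\epsilon)}$ points, and with probability $o(1)$ in any set of $2^{n(h-\epsilon)}$ points. Both statements survive conditioning on $\G$. The same statements hold for $x_{n_k}$, with $k$ and the entropy of the system in place of $n$ and $h$, since distinct maps take distinct values at a typical $x$. Now $x_{n_k}$ and $x_{\lfloor\bar\tau k\rfloor}$ are joined by a path of length $o(k)$, and a point is joined in this way to only $2^{o(k)}$ points. So the entropy is $\bar\tau h$.

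{\it The real case.} By (ii), $\nu(\R)>0$. The martingale $\nu(g_{a_1\cdots a_n}^{-1}(\R))$ converges to the indicator of $\{Z\in\R\}$. So for $0<\epsilon<\nu(\R)$ some word has $\nu(g_w^{-1}(\R))>1-\epsilon$. Then $g_w$ is real on an infinite subset of $\R\cap\overline\Delta_0$, and it commutes with conjugation. Being injective, it satisfies $g_w^{-1}(\R)\subset\R$. Hence $\nu(\R)=1$, and the same reasoning shows that every $g_a$ is real.
\end{proof}

Since $\nu\ll\mu$, the two measures have the same local dimensions $\nu$-almost everywhere. The upper and lower local dimensions of $\mu$ do not increase along paths, because $\mu(\gamma_0(E))\ge\mu(E)/d_2$ for small Borel sets $E$. By ergodicity they are constant. It therefore suffices to prove Theorem \ref{general} for $\nu$. Only the ratio $h/\chi$ matters, so {\it in Sections 3--5 the letters $h$ and $\chi$ denote the entropy and the exponent of the system $(g_a)$.}

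\section{Sets carrying the stationary measure}

We constantly use Koebe's theorem. For $\psi$ injective and holomorphic on $\Delta$, and $|z|,|z'|\le1/2$, it gives $|\psi''/\psi'|\le C$ and $|\psi(z)-\psi(z')|\asymp|\psi'(0)||z-z'|$. In particular, $g_w(\overline\Delta_0)$ has diameter at most $2^{-n}$ if $w$ has length $n$, and
$$\ell(w)+1\le\ell(wa)\le\ell(w)+\ell(a)+C .$$
Write $Z_j:=\lim_n g_{a_{j+1}\cdots a_n}(0)$. Then $Z_0=Z$ and $\chi=-\EE\log|g_{a_1}'(Z_1)|$. Note also that $H(a_1)=\bar\tau\log d_2$ is finite.

\begin{lemma}\label{exact}
The measure $\nu$ is exact dimensional. Its dimension $\alpha$ satisfies
\begin{equation}\label{info}
I(a_1\cdots a_n;Z)=n\alpha\chi\qquad(n\ge1),
\end{equation}
and $0<\alpha\le\min(\kappa,h/\chi)$.
\end{lemma}

\begin{proof}
We follow \cite{FH}. Put
$$\iota_r:=\log\frac{(g_{a_1})_*\nu(\D(Z,r))}{\nu(\D(Z,r))}\le-\log p_{a_1}.$$
By differentiation of measures, $\iota_r$ converges almost surely as $r\to0$, and the limit has mean $I(a_1;Z)$. By Besicovitch's covering theorem, the event that $a_1=a$ and $\inf_rp_a2^{\iota_r}<2^{-t}$ has probability at most $\min(p_a,C2^{-t})$. Integrating in $t$ and summing over $a$ shows that $\sup_r|\iota_r|$ is integrable.

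Fix a small $\epsilon>0$ and then a small $r_*$. For $0\le j\le n$ put $r_j^\pm:=r_*\prod_{i=j+1}^n(1\pm\epsilon)|g_{a_i}'(Z_i)|$. Then
$$g_{a_j}(\D(Z_j,r_j^+))\subset\D(Z_{j-1},r_{j-1}^+),\qquad g_{a_j}(\D(Z_j,r_j^-))\supset\D(Z_{j-1},r_{j-1}^-).$$
Let $\Sigma_n^\pm$ be the sum over $0\le j<n$ of $\iota_{r_j^\pm}$, evaluated at the sequence $a_{j+1}a_{j+2}\cdots$. Iterating these inclusions gives
$$\nu(\D(Z,r_0^+))\ge2^{-\Sigma_n^+}\nu(\D(Z_n,r_*)),\qquad \nu(\D(Z,r_0^-))\le2^{-\Sigma^-_n}.$$
The factor $\nu(\D(Z_n,r_*))$ is bounded below, since $\supp\,\nu$ is compact. We have $r_j^\pm\le2^{j-n}$. Birkhoff's theorem, applied to $\sup_{r\le\delta}|\iota_r-\lim\iota|$ with $\delta\to0$, gives $\Sigma_n^\pm/n\to I(a_1;Z)$. Moreover $n^{-1}\log r_0^\pm\to-\chi+\log(1\pm\epsilon)$. So $\nu$ is exact dimensional and $\alpha\chi=I(a_1;Z)$.

Given $a_1,\ldots,a_{j-1}$, the points $Z$ and $Z_{j-1}$ determine each other. The chain rule then gives (\ref{info}). Its left side is at most $H(g_{a_1\cdots a_n})$, so $\alpha\chi\le h$. Clearly $\alpha\le\kappa$. If $\alpha=0$, then $(g_a)_*\nu=\nu$, and $\nu$ is a Dirac mass. This is impossible, since $\nu\le\bar\tau\mu$.
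\end{proof}

In particular $H_T(Z)=\alpha T+o(T)$. For $T\ge0$, let $w(T)$ be the shortest initial word with $\ell(w(T))\ge T$. Then $Z=g_{w(T)}(Z')$, where $Z'$ has law $\nu$ and is independent of $w(T)$. An interval $[t,t+1)$ contains at most one of the numbers $\ell(a_1\cdots a_n)$. Hence
\begin{equation}\label{over}
\PP\big(\ell(w(T))>T+M\big)\le\sum_{j\ge0}\PP\big(\ell(a_1)>M+j-C\big).
\end{equation}
The right side does not depend on $T$, and tends to $0$ as $M\to\infty$.

We say that a random point $Y$ is {\it $(\alpha',B)$-sparse} if for every $R>0$ there is a set $E$ with $\PP(Y\in E)\ge0.99$, whose intersection with any disc of radius $R$ can be covered by $2^{\alpha'B}$ discs of radius $2^{-B}R$. It is essential below that $B$ does not depend on $R$.

\begin{proposition}\label{sparse}
Let $\alpha'>\alpha$. For all large $B$ and all injective holomorphic $\psi$ on $\Delta$, the point $\psi(Z)$ is $(\alpha',B)$-sparse.
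\end{proposition}

\begin{proof}
For integers $T\ge0$ put $\xi_T:=\log\big(\nu([Z]_T)/\nu([Z]_{T+B})\big)\ge0$. We show that $\xi_T/B\to\alpha$ in probability as $B\to\infty$, uniformly in $T$. Fix $\epsilon>0$, and choose $M$ so that (\ref{over}) is at most $\epsilon$.

Let $T'\ge T$, and condition on $w(T'-T)$. With probability at least $1-\epsilon$, the corresponding map is a scaling by $2^{T-T'}$ up to a distortion $C2^M$. Conditioning decreases $\EE\xi_{T'}=H([Z]_{T'+B}\,|\,[Z]_{T'})$. Therefore $\EE\xi_{T'}\ge(1-\epsilon)(\EE\xi_T-C_\epsilon)$. The Ces\`aro means of the left side tend to $\alpha B$. So
$$\EE\xi_T\le\alpha B/(1-\epsilon)+C_\epsilon\qquad\mbox{for every }T.$$

By Egorov's theorem there is a set $A$ with $\nu(A)\ge1-\epsilon$ and $\nu(A\cap\D(y,r))\le C_\epsilon r^{\alpha-\epsilon}$ for all $y$ and $r$. Let $\nu'\le\nu$ be the part of the law of $Z$ where $\ell(w(T))\le T+M$ and $Z'\in A$. Its mass is at least $1-2\epsilon$. Let $P'\subset P$ be dyadic squares of levels $T+B$ and $T$, and let $P^*$ be the $C2^{-T}$-neighbourhood of $P$. Only words with $g_w(\overline\Delta_0)\subset P^*$ contribute to $\nu'(P')$, so
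$$\nu'(P')\le C_\epsilon2^{-(\alpha-\epsilon)B}\nu(P^*).$$
The sets $P^*$ have bounded overlap. So outside probability $C\epsilon$, the squares containing $Z$ satisfy $\nu(P^*)\le\nu(P)/\epsilon$ and $\nu(P')\le2\nu'(P')$. Then $\xi_T\ge(\alpha-\epsilon)B-C_\epsilon$. Together with the bound on the mean, this proves the convergence.

Take $\alpha<\alpha''<\alpha'$. The set $\{\xi_T\le\alpha''B\}$ has measure at least $0.99$, and contains at most $2^{\alpha''B}$ squares of level $T+B$ in each square of level $T$. Its image under $\psi$ serves for $R\asymp2^{-T}|\psi'(0)|$. The set for $T=0$ also serves for all larger $R$.
\end{proof}

\section{Distribution of the multipliers}

From now on $\mu$ is nonlinear. If $\kappa=1$, the maps $\psi$ and the points $y$ in this section are taken real.

\begin{proposition}\label{mult}
Let $\beta<\kappa$. There are integers $J,\ell_0$ and a number $p_*>0$ such that the following holds for all large integers $B$. Let $\psi$ be injective and holomorphic on $\Delta$, and let $y\in\overline\Delta_0$. For a random word $s$ of length $J(2B+\ell_0)$, put $t_s:=1/(\psi\circ g_s)'(y)$. Then there are disjoint sets ${\cal S}$ of words, of total probability at least $p_*$, each with a number $t_0>0$ such that $t_0\le|t_s|\le2t_0$ on ${\cal S}$ and
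$$\PP\big(|t_s-z|\le2^{-B}t_0\,\big|\,s\in{\cal S}\big)\le2^{-\beta B}\qquad\mbox{for all }z\in\C.$$
\end{proposition}

The idea is that $\ln t_s$ is essentially a sum of independent terms. Changing a few letters in one term changes it by a conformal image of $Z$, and a sum of many such images has almost full dimension. We write $\lambda_\psi$ for the holomorphic logarithm of $\psi'$ with ${\rm Im}\,\lambda_\psi(0)\in[0,2\pi)$, and $\lambda_w:=\lambda_{g_w}$. These functions have uniformly bounded imaginary parts and derivatives on $\D(0,1/2)$.

\begin{lemma}\label{readers}
There are words $R^0,R^1$ of the same length $\ell_0$ such that, for every injective holomorphic $\psi$ on $\Delta$, the function $f_\psi:=\lambda_{\psi\circ g_{R^1}}-\lambda_{\psi\circ g_{R^0}}$ is injective on $\Delta$ and satisfies $c\le|f_\psi'(0)|\le C$.
\end{lemma}

\begin{proof}
Let $N^0\ne N^1$ be the limits in Proposition \ref{induce}(iv). The support of $\nu$ is infinite, so it contains a point where $c_0:=N^1-N^0$ is not zero. Take a small disc $U$ around this point, and a word $R$ with $g_R(\Delta)\subset U$. On $\D(0,1/2)$ we have $\lambda_{\psi\circ g_w}'=g_w''/g_w'+O(|g_w'(0)|)$, uniformly in $\psi$. Let $w^0,w^1$ be long words of equal length from the two sequences. The derivative of $\lambda_{\psi\circ g_{w^1}}-\lambda_{\psi\circ g_{w^0}}$ is then within $|c_0|/2$ of $c_0$ on $U$, so this function is injective on $U$. Take $R^k:=w^kR$.
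\end{proof}

\begin{lemma}\label{clt}
Let $\beta'<\kappa$. There is $J_0$ such that, for any $f_1,\ldots,f_{J_0}$ of the form $f_\psi$ and independent points $Y_i$ of law $\nu$,
$$H_B\Big(\sum f_i(Y_i)\Big)\ge\beta'B-O(1).$$
\end{lemma}

\begin{proof}
Let $\phi$ be injective and holomorphic on $\Delta$, with $\phi(0)=0$ and $|\phi'(0)|=1$. If $\kappa=2$, the point $\phi(Z)$ is not confined to a line, because $\nu$ charges no analytic arc. If $\kappa=1$ and $\phi$ is real, it is real and not constant. By compactness of the family of such $\phi$, its covariance in $\R^\kappa$ is bounded below.

Fix $M$ so that (\ref{over}) is at most $1/4$. Given $T$, write $Y_i=g_{w_i}(Y_i')$, where $w_i$ is the word $w(T)$ of $Y_i$. Condition on all the $w_i$. The variables $2^Tf_i(Y_i)$ are then independent and uniformly bounded after centring. Those with $\ell(w_i)\le T+M$ have covariance bounded below. With probability tending to $1$ as $J_0\to\infty$, they form at least half of the total.

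Take $J_0=4^j$ and put $\Sigma:=\sum f_i(Y_i)$. On this event, the centred variable $2^{T-j}\Sigma$ has covariance in a fixed compact set of nondegenerate matrices, so $H_{T-j}(\Sigma)\le C$. Fix an integer $l$. By the central limit theorem, for large $j$ each square of level $T-j+l$ has probability at most $C2^{-\kappa l}$. The constants do not depend on $l$, $j$ or $T$. Removing the conditioning can only increase conditional entropy. So for large $l$, and then large $j$,
$$H\big([\Sigma]_{T-j+l}\,\big|\,[\Sigma]_{T-j}\big)\ge\beta'l\qquad\mbox{for all }T\ge j.$$
Now sum over $T=j,\,j+l,\,j+2l,\ldots$
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{mult}.} Choose $\beta<\beta_1<\beta_2<\beta'<\kappa$ and $Q$ with $(1-2^{-Q})\beta'>\beta_2$. Put $J:=QJ_0$. Write
$$s=R_1v_1b_1\,R_2v_2b_2\cdots R_Jv_Jb_J,$$
where the $R_i$ have length $\ell_0$, and the $v_i$ and $b_i$ have length $B$. Condition on all the $b_i$. Put $\psi_1:=\psi$, $\psi_i:=g_{b_{i-1}}$ for $i>1$, and $y_i:=g_{b_i}(y)$. The set $g_{b_i}(\overline\Delta_0)$ has diameter at most $2^{-B}$. So the chain rule gives, modulo $2\pi i$,
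\begin{equation}\label{sum}
-\ln t_s={\rm const}+\sum_{i=1}^J\Big(\lambda_{\psi_i\circ g_{R_i}}(g_{v_i}(y_i))+\lambda_{v_i}(y_i)\Big)+O(2^{-B}).
\end{equation}

Divide the indices into $Q$ groups of size $J_0$. Let $A_q^k$ be the sum of the terms of group $q$ when all its $R_i$ equal $R^k$. The pairs $(A_q^0,A_q^1)$ are independent for different $q$. Their differences are
$$A_q^1-A_q^0=\sum_{i\in\,{\rm group}\ q}f_{\psi_i}(g_{v_i}(y_i)).$$
Each $g_{v_i}(y_i)$ is within $2^{-B}$ of a point of law $\nu$, and these points can be taken independent. By Lemma \ref{clt}, $H_B(A_q^1-A_q^0)\ge\beta'B-O(1)$.

If $\Sigma$ is independent of the pair $(A^0,A^1)$, Ruzsa's triangle inequality \cite{Ruzsa} gives
$$H_B(A^1-A^0)+H_B(\Sigma)\le H_B(\Sigma+A^0)+H_B(\Sigma+A^1)+O(1).$$
This is submodularity of entropy after discretization: each of $(A^0,A^1)$ and $(\Sigma+A^0,\Sigma+A^1)$ determines $A^1-A^0$, and together they determine $(\Sigma,A^0,A^1)$. We can therefore choose $k_1,\ldots,k_Q\in\{0,1\}$ successively so that the partial sums $\Sigma_q:=A_1^{k_1}+\cdots+A_q^{k_q}$ satisfy
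$$H_B(\Sigma_q)\ge\tfrac12\big(H_B(\Sigma_{q-1})+\beta'B\big)-O(1).$$
Condition on this choice of the $R_i$. It has probability at least $\min(p_{R^0},p_{R^1})^J$. The sum in (\ref{sum}) has bounded imaginary part. Hence $H_B(\ln t_s)\ge\beta_2B$ for large $B$, with the argument of $t_s$ taken in $[0,2\pi)$.

Let $e:=\lfloor\log|t_s|\rfloor$. Its mean distance from a constant is $O(B)$, so $H(e)=O(\log B)$. Let $2^{-\xi}$ be the conditional probability, given $e$, of the square $[\ln t_s]_B$. Then $\EE\xi\ge\beta_2B-O(\log B)$. For each $e$ there are only $O(2^{2B})$ squares, so $\EE(\xi;\,\xi>3B)=o(1)$. It follows that $\PP(\xi\ge\beta_1B)\ge p_1:=(\beta_2-\beta_1)/4$.

For each value of $e$, let ${\cal S}$ be the set of words with this value and with $\xi\ge\beta_1B$. Keep ${\cal S}$ if its conditional probability given $e$ is at least $p_1/2$. The sets kept have total probability at least $p_1/2$. In each of them, every square has conditional probability at most $2p_1^{-1}2^{-\beta_1B}$. With $t_0:=2^e$, a disc of radius $2^{-B}t_0$ corresponds to a bounded number of squares. Finally, take the union of these families over all values of the $b_i$.\hfill$\square$

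\section{Separation of inverse branches}

The following proposition says that randomly multiplied translates of a sparse measure can be told apart. There is no lower bound on the size of the translations, and no error term for each scale.

\begin{proposition}\label{detect}
Let $0<\alpha'<\beta$ and $C_0>0$. There is $c>0$ such that the following holds for all large $B$. Let $W$, $s$, $Y$ be independent, and let $\rho>0$. Assume that:
\begin{enumerate}
\item[\rm(a)] $W$ takes finitely many values $w$, each with probability at least $2^{-C_0B}$, and a point $v_w\in\C$ is attached to each value;
\item[\rm(b)] $s$ is discrete, $1\le|t_s|\le2$, and $\PP(|t_s-z|\le2^{-B})\le2^{-\beta B}$ for all $z$;
\item[\rm(c)] $Y$ is $(\alpha',B)$-sparse, with values in a compact set $\Omega$;
\item[\rm(d)] $\Phi_{w,s}:\Omega\to\C$ are continuous injective maps, and $\Phi_{w',s}(y)=\Phi_{w,s}(y')$ implies
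$$|y'-y-t_s(v_{w'}-v_w)|\le2^{-B}\max(|v_{w'}-v_w|,\rho).$$
\end{enumerate}
If $\theta$ is the law of $v_W$, then
$$I\big(W;\Phi_{W,s}(Y)\,\big|\,s\big)\ge-c\,\EE\log\theta(\D(v_W,2\rho)).$$
\end{proposition}

\begin{proof}
Put $\Phi:=\Phi_{W,s}(Y)$ and $b:=\lfloor(\beta-\alpha')B/8\rfloor$. For $i\in\mathbb Z$ put $r_i:=2^{ib}\rho$ and $R_i:=r_{i+2}$. Consider nested grids of squares of sides $R_i$, and let $W_i$ be the square of side $R_i$ containing $v_W$. Let $Q:=\lceil B/b\rceil$. This integer is bounded, and $R_{i-Q}\le2^{-B}R_i$.

{\it One scale.} Fix $i\ge0$ and condition on $W_i$. Let $\theta'$ be the conditional law of $v_W$, and put $m(w):=\theta'(\D(v_w,r_i))$. Let $E\subset\Omega$ be the set given by (c) for the radius $4R_i$. For a value $P$ of $W_{i-Q}$, let ${\cal T}_P$ be the set of pairs $(s,z)$ such that $z\in\Phi_{w,s}(E)$ for some $w$ with $v_w\in P$. Given $W_{i-Q}=P$, the pair $(s,\Phi)$ lies in ${\cal T}_P$ with probability at least $0.99$.

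Fix $w$ with $v_w\in P$, and let $v_{w'}\in W_i$ satisfy $|v_{w'}-v_w|>r_i$. Suppose that $(s,\Phi_{w',s}(y))\in{\cal T}_P$. By (d), the point $y+t_s(v_{w'}-v_w)$ is within $C2^{-B}R_i$ of $E\cap\D(y,4R_i)$. For fixed $y$, this confines $t_s$ to $2^{\alpha'B}$ discs of radius $C2^{2b-B}$. By (b), the probability is at most $C2^{\alpha'B+4b-\beta B}\le2^{-b}$. So without conditioning on $W_{i-Q}$, the set ${\cal T}_P$ has probability at most $m(w)+2^{-b}$.

If $m(w)\le2/3$, the relative entropy of these two laws of $(s,\Phi)$ is therefore at least
$$0.99\log\frac1{m(w)+2^{-b}}-0.081\ \ge\ \frac12\log\frac1{m(w)+2^{-b}}\ \ge\ c\log\frac1{m(w)}.$$
Here $0.081$ bounds the entropy of an event of probability at least $0.99$, and the last step uses $m(w)\ge2^{-C_0B}$. Mutual information is the mean of this relative entropy, which is never negative. Hence
$$I(W_{i-Q};\Phi\,|\,s)\ge c\,\EE\big(-\log m(W);\ m(W)\le2/3\big).$$

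Let $\eta$ be the probability that $m(W)\le2/3$. The last expectation is at least $\eta\log(3/2)$. Any two points $v_w$ with $m(w)>2/3$ are within $2r_i$ of each other. For such a point, $\theta'(\D(v_w,2r_i))\ge\max(2/3,1-\eta)$, and so $-\log\theta'(\D(v_w,2r_i))\le C\eta$. Averaging over $W_i$, we obtain
\begin{equation}\label{one}
I(W_{i-Q};\Phi\,|\,s,W_i)\ge-c\,\EE\log\theta'(\D(v_W,2r_i)).
\end{equation}

{\it All scales.} Choose $i_1$ so that $r_{i_1}$ exceeds the diameter of $\supp\,\theta$. Translate all the grids by one vector, uniformly distributed in a square of side $R_{i_1}$. Let $0\le i\le i_1$. With probability at least $1/2$, a given point $v_w$ is at distance more than $R_i/8\ge2r_{i+1}$ from the boundary of its square. In that case
$$\theta'(\D(v_w,2r_i))\le\frac{\theta(\D(v_w,2r_i))}{\theta(\D(v_w,2r_{i+1}))}.$$
The integrand $-\log\theta'$ in (\ref{one}) is always nonnegative. Average (\ref{one}) over the translation, and sum over $0\le i\le i_1$. The right side telescopes, and is at least $-\frac c2\EE\log\theta(\D(v_W,2\rho))$. By the chain rule, applied in each residue class of $i$ modulo $Q$, the left side is at most $Q\,I(W;\Phi\,|\,s)$.
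\end{proof}

To verify (d), we need the difference of two branches to be almost constant on a small disc, even when this difference is tiny. This is where we use that $F$ is algebraic. Put $d:=\max(d_1,d_2)$, and let $\tau(w)$ be the sum of the lengths $\tau(a)$ of the letters of $w$.

\begin{lemma}\label{alg}
Suppose that $V:=g_{w'}-g_w$ is not identically zero, and put $q:=2\deg(\zeta)\,d^{\tau(w)+\tau(w')}$. Then $V$ has at most $q$ zeros in $\Delta$, and for $|z|\le1/25$,
$$|V'(z)/V(z)|\le Cq/\min\big(1,\dist(z,V^{-1}(0))\big).$$
\end{lemma}

\begin{proof}
By Proposition \ref{induce}(v), the quotient of $\zeta\circ g_{w'}-\zeta\circ g_w$ by $V$ is holomorphic on $\Delta$, and is bounded above and below uniformly in $w,w'$. Its logarithmic derivative is thus bounded on $\D(0,1/2)$. So we may replace $V$ by $\zeta\circ g_{w'}-\zeta\circ g_w$, and assume that it is not constant. The pairs of paths of lengths $\tau(w)$ and $\tau(w')$ with a common origin form a compact curve. The disc $\Delta$ embeds in this curve, and $V$ is the restriction of a meromorphic function of degree at most $q$. Hence $V$ takes each value at most $q$ times.

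Put $u:=\ln|V|$, and let $M(r)$ be its maximum on $|z|=r$. Let $M(1/100)<t<M(1/2)$. Every circle $|z|=r$ with $1/2\le r<3/4$ meets $\{u>t\}$. Either all these circles meet $\{u=t\}$, or one of them lies in $\{u>t\}$, in which case $\{u=t\}$ meets every radius outside $\Delta_0$. In both cases the level set has length at least $c$. Along it, $\int|\nabla u|\le2\pi q$. By Cauchy--Schwarz, $\int_{u=t}|\nabla u|^{-1}\ge c/q$. The coarea formula now gives $M(1/2)-M(1/100)\le Cq$.

We use Landau's lemma \cite[\S3.9]{Tit}. If $|V|<e^M|V(z_0)|$ on $\D(z_0,R)$, with $M>1$, then on $\D(z_0,R/4)$ we have $V'/V=\sum(z-z_j)^{-1}+O(M/R)$, where the $z_j$ are the zeros in $\D(z_0,R/2)$. Apply this with $R=1/4$ and $M=Cq$, at a point $z_0$ where $|V|$ is maximal on $\overline\Delta_0$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{general}.} By Lemma \ref{exact}, it remains to show that $\alpha<\kappa$ implies $h\le\alpha\chi$. Fix $\alpha<\alpha'<\beta<\kappa$, and let $J,\ell_0,p_*$ be given by Proposition \ref{mult}. Fix a small $\epsilon>0$, and let $n\to\infty$. Put
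$$B:=\lfloor\epsilon n\rfloor,\quad m:=J(2B+\ell_0)+2B,\quad B':=m\chi+3B,\quad L_k:=(k+m)\chi .$$
Then $B'\le C_1\epsilon n$, with $C_1$ independent of $\epsilon$. We use integers $k$ with $B'/\chi\le k\le C_2n$, where the integer $C_2$ is chosen in Step 4. All terms $o(n)$ are uniform in $k$.

Call a word $w$ of length $j\in[B,C_2n]$ {\it typical} if $|\ell(w)-j\chi|\le\eta_nn$ and $\tau(w)\le2\bar\tau j$. Here $\eta_n\to0$ so slowly that a random word is typical with probability $1-o(1)$. Typical words of length $n$ have $p_w\ge2^{-Cn}$, so there are at most $2^{Cn}$ of them.

\medskip
{\it Step 1. Entropy at a point.} Let $w$ be a random word of length $n$, conditioned to be typical. For $x\in\overline\Delta_0$ and $0\le L\le\infty$ put
$$\HH(x,L):=H\big([g_w(x)]_{n\chi+L},\,[\lambda_w(x)]_{B'}\big),\qquad \HH(L):=\int\HH(x,L)\,d\nu(x).$$
For $L=\infty$ we use the exact value $g_w(x)$. These numbers increase with $L$ and are $O(n)$.

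The point $g_w(x)$ is within $2^{-n\chi+o(n)}$ of $g_w(Z')$, where $Z'$ is independent of law $\nu$. The law of $g_w(Z')$ is that of $Z$ conditioned on an event of probability $1-o(1)$. Also, $\lambda_w(x)$ lies in a rectangle of size $o(n)\times O(1)$. Hence
\begin{equation}\label{up}
\HH(x,L)\le n\alpha\chi+2L+2B'+o(n).
\end{equation}
Atypical words carry entropy $o(n)$, by the law of large numbers in $L^1$ for $-\log p_w$. So
\begin{equation}\label{low}
\HH(x,\infty)\ge nh-o(n)
\end{equation}
whenever distinct typical maps take distinct values at $x$.

Let $w,w'$ be typical with $[\lambda_w(x)]_{B'}=[\lambda_{w'}(x)]_{B'}$, and put $V:=g_{w'}-g_w$. If $|\xi-x|\le2^{-k\chi+o(n)}$, Taylor's formula and $k\chi\ge B'$ give
\begin{equation}\label{taylor}
|V(\xi)-V(x)|\le2^{-n\chi-k\chi-B'+o(n)}=2^{-n\chi-L_k-3B+o(n)}.
\end{equation}
Moreover $|\lambda_w(\xi)-\lambda_w(x)|\le2^{-B'+o(n)}$. So for $L\le L_k+B$, the data defining $\HH(x,L)$ and $\HH(\xi,L)$ determine each other up to $2^{o(n)}$ choices. Let $u$ be a random word of length $k$, and put $x_u:=g_u(0)$. If $u$ is typical, then $x_u$ is within $2^{-k\chi+o(n)}$ of $g_u(Z')$, and $g_u(Z')$ has law $\nu$. Therefore
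\begin{equation}\label{move}
\EE\,\HH(x_u,L)=\HH(L)+o(n)\qquad(L\le L_k+B).
\end{equation}

\medskip
{\it Step 2. A point reveals little about the branch.} Take independent random words $w,u,s,u'$ of lengths $n$, $k$, $m-2B$, $2B$. Put $N:=n+k+m$ and $Z=g_{wusu'}(Z')$. Given $u$, define the {\it class} of a typical $w$ to be
$$\big([g_w(x_u)]_{n\chi+L_k},\,[\lambda_w(x_u)]_{B'}\big).$$
Each atypical word forms a class by itself. Let $\Q$ consist of $u$, $s$, $u'$ and the class of $w$.

Suppose that $w$, $u$ and $su'$ are typical. Then $Z$ is within $2^{-N\chi+o(n)}$ of $g_w(\xi)$, where $\xi:=g_{usu'}(0)$. By (\ref{taylor}), $\Q$ determines $g_w(\xi)$ with the same precision. The other words have probability $o(1)$. Hence $H([Z]_{N\chi}\,|\,\Q)=o(n)$, and
$$I(\Q;Z)\ge H_{N\chi}(Z)-o(n)=N\alpha\chi-o(n).$$
On the other hand, $I(wusu';Z)=N\alpha\chi$ by (\ref{info}). Since $\Q$ is a function of $wusu'$,
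\begin{equation}\label{hidden}
I(w;Z\,|\,\Q)=o(n).
\end{equation}

\medskip
{\it Step 3. A point reveals the fine differences.} Let $L_k\le L\le\infty$. Call $u$ {\it $L$-good} if it is typical and, for any two typical words $w,w'$ in one class and any $\xi\in g_u(\overline\Delta_0)$,
\begin{equation}\label{good}
|V(\xi)-V(x_u)|\le2^{-3B/2}\max\big(|V(x_u)|,\,|g_w'(x_u)|2^{-L}\big).
\end{equation}
We claim that
\begin{equation}\label{gain}
\EE\big(\HH(x_u,L)-\HH(x_u,L_k);\ u\mbox{ is $L$-good}\big)=o(n).
\end{equation}

Fix an $L$-good $u$, a word $u'$, and a class of typical words. Let $\Lambda$ be the derivative at $x_u$ of one map of the class. Apply Proposition \ref{mult} with $\psi=g_u$ and $y=g_{u'}(0)$, and condition on one of the sets ${\cal S}$. Since the class does not depend on $s$, the variables $w$, $s$ and $Y:=g_{u'}(Z')$ are still independent. We apply Proposition \ref{detect} with the multipliers $t_s/t_0$ and with
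$$\Omega:=g_{u'}(\overline\Delta_0),\qquad\Phi_{w,s}:=g_{wus},\qquad v_w:=t_0\,g_w(x_u)/\Lambda,\qquad\rho:=t_02^{-L}.$$
If $L=\infty$, we take for $\rho$ any number less than half of the least nonzero distance between the $v_w$.

Condition (a) holds with $C_0=C/\epsilon$. Conditions (b) and (c) are Propositions \ref{mult} and \ref{sparse}. For (d), suppose that $g_{w'}(\xi)=g_w(\xi')$, with $\xi=g_{us}(y)$, $\xi'=g_{us}(y')$ and $y,y'\in\Omega$. Then $g_w(\xi')-g_w(\xi)=V(\xi)$. The sets $\Omega$ and $g_u(\overline\Delta_0)$ have diameter at most $2^{-2B}$, and $g_w'(x_u)=\Lambda(1+O(2^{-B'}))$. By Koebe's theorem,
$$y'-y=t_s\Lambda^{-1}V(\xi)\,\big(1+O(2^{-2B})\big).$$
Together with (\ref{good}), this gives (d).

Since $|\Lambda|=2^{-n\chi+o(n)}$, the lower bound in Proposition \ref{detect} is $c$ times the entropy of $[g_w(x_u)]_{n\chi+L}$ in the class, up to $o(n)$. The average of this entropy over the classes is $\HH(x_u,L)-\HH(x_u,L_k)$. Now sum over ${\cal S}$, $u'$ and $u$, and drop the other contributions, which are nonnegative. We find that $I(w;Z\,|\,\Q)$ is at least $cp_*$ times the left side of (\ref{gain}), minus $o(n)$. The claim follows from (\ref{hidden}).

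\medskip
{\it Step 4. Conclusion.} By (\ref{taylor}), every typical $u$ is $(L_k+B)$-good. So (\ref{gain}) and (\ref{move}) give
$$\HH(L_k+B)=\HH(L_k)+o(n).$$
Start from $k_0:=\lceil B'/\chi\rceil$, for which $L_{k_0}\le2B'+O(1)$, and increase $k$ in steps of at most $B/\chi$. We reach $k=C_2n$ after a number of steps which is bounded independently of $n$. By (\ref{up}),
\begin{equation}\label{exp}
\HH(L_{C_2n})\le n\alpha\chi+6C_1\epsilon n+o(n).
\end{equation}

It remains to treat all smaller scales at once. Let ${\cal Z}$ be the set of zeros of the nonzero differences $V$ of typical maps of length $n$. By Lemma \ref{alg} there is $C_3$ such that $\#{\cal Z}\le2^{C_3n}$ and $|V'/V|\le2^{C_3n}/\min(1,\dist(\cdot,{\cal Z}))$ on $\D(0,1/25)$. Put $C_4:=4C_3/\alpha$. On sets of measure arbitrarily close to $1$, the mass of $\nu$ in discs of radius $r$ is $O(r^{\alpha/2})$. So the $2^{-C_4n}$-neighbourhood of ${\cal Z}$ has measure $o(1)$.

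Choose $C_2\ge C_3+C_4+3$ and take $k=C_2n$. With probability $1-o(1)$, the disc $\D(x_u,2^{-k})$ is at distance at least $2^{-C_4n-1}$ from ${\cal Z}$. This disc contains $g_u(\overline\Delta_0)$, and on it $V(\xi)=V(x_u)(1+O(2^{-3n}))$. So with probability $1-o(1)$, the word $u$ is $\infty$-good and (\ref{low}) holds at $x_u$. Combining (\ref{low}), (\ref{gain}), (\ref{move}) and (\ref{exp}), we get
$$nh\le\HH(L_{C_2n})+o(n)\le n\alpha\chi+6C_1\epsilon n+o(n).$$
Divide by $n$, let $n\to\infty$, and then let $\epsilon\to0$. This proves Theorem \ref{general}, and with it Theorem \ref{main}.\hfill$\square$

\section{Sets with shared preimages}

Let $f,g$ be nonconstant rational functions of degrees $p>q$. The correspondence $F=f\circ g^{-1}$ is given by $\pi_1=g$ and $\pi_2=f$. The letters $\mu$, $h$, $\chi$ refer again to $F$.

\begin{corollary}\label{shared}
Let $K$ be an infinite compact set with $f^{-1}(K)\subset g^{-1}(K)$. Then $K\supset\supp\,\mu$. If $F$ is not affine, the Hausdorff dimension of $K$ is at least $\min(\kappa,h/\chi)$.
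\end{corollary}

\begin{proof}
Every path from a point of $K$ stays in $K$. Since $K$ is infinite, it contains a point $z$ with $S(\{z\})<1$. By Lemma \ref{branches}, some path from $z$ is asymptotic to a $\PP$-typical path, and the latter accumulates on all of $\supp\,\mu$. Now apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{poly}
Let $f,g$ be polynomials of coprime degrees $p>q$ such that $F$ is not affine. Then
$$\dim\mu=\min\Big(\kappa,\frac{\log p}{\chi}\Big),\qquad \chi=\frac1p\int\log\Big|\frac{f'}{g'}\Big|\,d(f^*\mu).$$
\end{corollary}

\begin{proof}
Near infinity, a branch of $F^{-n}$ is a Puiseux series with leading exponent $q^n/p^n$. This fraction is in lowest terms, so the series has at least $p^n$ distinct determinations. Hence $h=\log p$. The support of $\mu$ is compact in $\C$, so $\chi$ can be computed in the Euclidean metric.
\end{proof}

\begin{remark}\label{rem}\rm
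Being affine forces critical relations. Suppose that $\pi_1$ and $\pi_2$ have different local degrees at a point $e$. An invariant affine structure cannot extend regularly to both $\pi_1(e)$ and $\pi_2(e)$. Its singularities propagate, in both directions, along unramified branches. So one of these two points has a finite orbit under the unramified branches of $F$ and $F^{-1}$.
\end{remark}

\begin{examples}\label{ex}\rm
1. In contrast with Zdunik's theorem, dimension $2$ occurs on open sets of parameters. Take $f(t)=t^p+c$ and $g(t)=t^q$, with $p,q$ coprime and $q<p<q^2$. Let $c$ be small, with $|{\rm Im}\,c|>|c|/2$. An annulus of width $O(|c|)$ around the unit circle is backward invariant, so it contains $\supp\,\mu$. Hence $\chi=\log(p/q)+O(|c|)$, and $\log p>2\chi$.

The correspondence is not affine. Indeed, the region $2|c|\le|z|<\infty$ is backward invariant, and each of its points has $p$ distinct unramified preimages. Since $p>q$, it contains no nonempty finite backward invariant set. Unramified branches lead from $0$ into this region. They also lead from $c$ to $e^{2\pi i/p}c$, and from there into the region. So Remark \ref{rem} applies with $e=0$.

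The branch $(z-c)^{q/p}$ near $1$ has an attracting fixed point $z_0$, with the non-real multiplier $\frac qp(1+c+O(c^2))$. Every point of the annulus has a path converging to $z_0$, so $z_0\in\supp\,\mu$. If $\kappa=1$, then $\supp\,\mu\cap\Delta_1$ is real by Proposition \ref{induce}. By Lemma \ref{branches}, some regular branch sends a neighbourhood of $z_0$ into $\Delta_1$. Then $\supp\,\mu$ lies in a smooth arc near $z_0$, which is incompatible with this multiplier. So $\kappa=2$, and $\dim\mu=2$.

2. The formula can fail for affine correspondences. Let $F$ be the union of the maps $z^2$, $e^{i\vartheta}z^2$ and $4z^2$, with $\vartheta/\pi$ irrational. A generic point has $6^n$ distinct $n$-th preimages, so $h/\chi=\log6>2$. The measure $\mu$ is invariant under rotations. Under $\mu$, the binary digits of $-\log|z|$ are independent, with probabilities $(2/3,1/3)$. Hence $\kappa=2$, while $\dim\mu=1+H(2/3,1/3)<2$.
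\end{examples}

\end{document}
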